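\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofofclaim}{\vspace{1ex}\noindent\emph{Proof of claim.}\hspace{0.5em}}{\hfill$\lozenge$\vspace{1ex}}

\newcommand{\setZ}{\mathbb{Z}}
\newcommand{\setQ}{\mathbb{Q}}
\newcommand{\setR}{\mathbb{R}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\sv}{\mathrm{sv}}

\title{Equivalent Weights with Quadratic Bit Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two weight vectors $c,\tilde c\in\setR^n$ are \emph{$N$-equivalent} if $cz$ and $\tilde cz$ have the same sign for every integer vector $z$ of length at most $N$. Every vector is $N$-equivalent to an integer vector with entries bounded by $(nN)^{O(n)}$. The bound that is known to be attainable in polynomial time is much larger, namely $2^{O(n^3)}N^{O(n^2)}$ (Frank and Tardos (1987)).

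We give a polynomial time algorithm that attains $2^{O(n^2)}N^{n-1}$. The exponent $n-1$ cannot be lowered. Replacing the factor $2^{O(n^2)}$ by $2^{O(n^{2-\varepsilon})}$ would give a polynomial time $2^{O(n^{1-\varepsilon})}$-approximation for the length of a shortest lattice vector. As a consequence of the algorithm, Knapsack with $n$ items has a kernel with $O(n^3)$ instead of $O(n^4)$ bits. The proof has an analogue of the \emph{critical vectors} that Rothvoß and Sanità used to bound the Chvátal rank: on each scale, $2n$ short integer constraints force a vector to approximate a multiple of $c$.
\end{abstract}

\section{Introduction}

In many optimization problems, a weight vector $c$ matters only through the signs of the numbers $cz$ for short integer vectors $z$. This is the case when we compare the cost of two $0/1$ solutions, or when we test whether a set of items fits into a knapsack. Formally, for a positive integer $N$ we call $c,\tilde c\in\setR^n$ \emph{$N$-equivalent} if
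\[
 \sign(\tilde cz)=\sign(cz)\qquad\text{for all } z\in\setZ^n \text{ with } \|z\|\le N .
\]
Here $\sign$ takes values in $\{-1,0,1\}$, and $\|\cdot\|$ is the Euclidean norm. The \emph{weight reduction problem} is to compute, for given $c\in\setQ^n$ and $N$, a short integer vector that is $N$-equivalent to $c$. The number $N$ is given in binary.

If running time is no concern, the answer is well understood. Cramer's rule gives an equivalent vector of length at most $nN^{n-1}$ (see Lemma~\ref{lem:cramer}). For threshold functions this argument goes back to Muroga, Toda and Takasu~\cite{MTT61}, and Håstad~\cite{Has94} showed that weights with $\Omega(n\log n)$ bits can be necessary there. Bounds for general boxes are given by Eisenbrand et al.~\cite{EHK23}. However, the argument uses a linear system with one constraint for every short $z$, and it is $\mathbf{NP}$-hard even to decide whether some nonzero $z\in\{-1,0,1\}^n$ has $cz=0$.

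Frank and Tardos~\cite{FT87} showed that weight reduction is nevertheless possible in polynomial time. Their algorithm preserves the signs for all $z$ with $\|z\|_1\le N-1$ and returns a vector with
\[
  \|\tilde c\|_\infty\le 2^{4n^3}N^{n(n+2)} .
\]
It finds up to $n$ simultaneous Diophantine approximations, each with $O(n^2+n\log N)$ bits per entry, and concatenates them. To our knowledge this is still the best bound for a polynomial time algorithm, which leaves open whether the dependence $N^{O(n)}$ of the existence bound can be reached efficiently.

The theorem of Frank and Tardos is the standard way to make an algorithm for a weighted problem strongly polynomial~\cite{GLS88}. Its technique was also used to bound the coefficients in branching proofs~\cite{DT20}. Etscheid, Kratsch, Mnich and Röglin~\cite{EKMR17} derived polynomial kernels for weighted problems from it, among them a kernel with $O(n^4)$ bits for Knapsack with $n$ items. For Subset Sum, $O(n^2)$ bits suffice if randomization is allowed~\cite{HN10}, and $O(n^{2-\varepsilon})$ bits do not suffice unless $\mathbf{NP}\subseteq\mathbf{coNP}/\mathrm{poly}$~\cite{JRW21}.

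The idea of approximating a vector on many scales appears in a result on a different topic. Rothvoß and Sanità~\cite{RS17} constructed polytopes in $[0,1]^n$ with Chvátal rank $\Omega(n^2)$; a matching upper bound was recently proved by Del Pia~\cite{DP26}. They take a knapsack vector $c$ and call an objective function \emph{critical} if it prefers a given point slightly above the knapsack hyperplane to all feasible $0/1$ points. Their key lemma shows that a critical vector must be a simultaneous Diophantine approximation of $c$, with a precision set by the height of that point. The proof takes an ideal solution and makes it fill the knapsack exactly with the help of an \emph{additive basis} contained in $c$. The lemma is then applied on a geometric sequence of scales. Our algorithm also works scale by scale and involves a similar implication, proved by rounding with a reduced lattice basis.

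Several other ideas that we use are known. The lattice in Section~\ref{sec:basis}, and the exclusion of short relations by long Gram--Schmidt vectors, come from integer relation finding, see Håstad, Just, Lagarias and Schnorr~\cite{HJLS89}. Inferring many signs from a few is the principle behind the linear decision trees of Kane, Lovett and Moran~\cite{KLM19}. Jiang~\cite{Jia22} saved a factor of $n$ in the oracle complexity of convex minimization by replacing iterated Diophantine approximation with a direct lattice argument. The embedding in Section~\ref{sec:converse} is a variant of a construction of Sloane, Vaishampayan and Costa~\cite{SVC11}.

Our main result shortens the weights of Frank and Tardos by a factor of $\Omega(n)$ in bit length.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial time algorithm that, given $c\in\setQ^n$ and a positive integer $N$, computes an $N$-equivalent vector $\tilde c\in\setZ^n$ with
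\[
  \|\tilde c\|\le 2^{n^2/2}(52n)^{n-1}\cdot N^{n-1}.
\]
\end{theorem}

The exponent of $N$ is best possible (see Appendix~\ref{sec:exponent}). The factor in front of $N^{n-1}$ comes from lattice reduction, and we show that this is unavoidable. Write $\sv(\Lambda)$ for the length of a shortest nonzero vector of a lattice $\Lambda$. In the problem $\mathrm{GapSVP}_\alpha$ we are given a basis of an integer lattice $\Lambda$ and a positive integer $r$, and we have to distinguish $\sv(\Lambda)\le r$ from $\sv(\Lambda)>\alpha r$. Throughout the paper, $\gamma(n)$ is a nondecreasing function with positive integer values that is computable in time polynomial in $n$.

\begin{theorem}\label{thm:converse}
Suppose that a polynomial time algorithm computes, for all $c\in\setZ^n$ and all $N$, an $N$-equivalent integer vector of length at most $(\gamma(n)N)^{n-1}$. Then $\mathrm{GapSVP}_\alpha$ with $\alpha=4\sqrt d\cdot\gamma(d+1)$ can be solved in polynomial time for lattices of rank $d$.
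\end{theorem}

In particular, a bound of $2^{O(n^{2-\varepsilon})}N^{n-1}$ with $0<\varepsilon<1$ would give $\alpha=2^{O(d^{1-\varepsilon})}$. The best polynomial time factor that we know of is $2^{O(d\log\log d/\log d)}$. Theorem~\ref{thm:converse} concerns bounds that hold for all $N$, and its proof uses exponentially large $N$. It does not exclude a better algorithm for small $N$ only.

\section{Outline}

We first describe the argument informally. Assume that $c$ is integral.
\begin{enumerate}
\item[(1)] \emph{Few constraints instead of all.} We look for a set $Y\subseteq\setZ^n$ of polynomial size such that the signs of $cy$ for $y\in Y$ imply the signs of $cz$ for all short $z$. The vectors in $Y$ may be longer than $N$, by a factor of $2^{O(n)}$. Once we have $Y$, linear programming and Cramer's rule give an equivalent vector of length $(2^{O(n)}N)^{n-1}$. The size of $Y$ does not enter this bound.

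\item[(2)] \emph{One scale at a time.} For each power of two $\theta$ we deal with those short $z$ that have $\theta/2<cz\le\theta$. A vector $w$ has the correct sign on all of them if, for some $\lambda>0$, the numbers $\lambda wz$ and $cz$ differ by less than $\theta/2$. So we need constraints that force $\lambda w$ to approximate $c$ with precision $\theta/(2N)$.

\item[(3)] \emph{Critical vectors are approximations.} We surround a point slightly above the hyperplane $cx=0$ by $2n$ points of the same height, and call $w$ \emph{critical} if it is positive on all of them. As in~\cite{RS17}, a critical vector cannot be tilted much against $c$. The difficulty is that the $2n$ points have to be integral. Lattice reduction gives a subspace that contains all relevant $z$, together with a basis that allows us to round within this subspace. The approximation is needed only there.

\item[(4)] \emph{The converse.} After scaling, every lattice is nearly isometric to the set of integer points in a hyperplane $cx=0$. If $c$ is short, Minkowski's theorem gives a short lattice vector. If $c$ is long, a shorter equivalent vector defines a second hyperplane that contains all short lattice vectors, and the rank drops by one.
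\end{enumerate}

\section{A general strategy to shorten a weight vector}

From now on we assume that $c\in\setZ^n\setminus\{\mathbf 0\}$. We can clear denominators, and the case $c=\mathbf 0$ is trivial.

\begin{definition}
A finite set $Y\subseteq\setZ^n$ is a \emph{witness set} for $(c,N)$ if every $w\in\setR^n$ that satisfies $\sign(wy)=\sign(cy)$ for all $y\in Y$ is $N$-equivalent to $c$.
\end{definition}

The set of all integer vectors of length at most $N$ is a witness set, but it is too large to be written down. The next lemma shows that any other witness set with short elements serves equally well.

\begin{lemma}\label{lem:cramer}
Let $Y\subseteq\setZ^n$ be a finite set that contains the unit vectors $e_1,\dots,e_n$, and let $\|y\|\le R$ for all $y\in Y$. Given $c$ and $Y$, one can compute in polynomial time a vector $\tilde c\in\setZ^n$ with $\|\tilde c\|\le nR^{n-1}$ and $\sign(\tilde cy)=\sign(cy)$ for all $y\in Y$.
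\end{lemma}
\begin{proof}
Let $\sigma_y:=\sign(cy)$ and consider the cone
\[
 C:=\big\{w\in\setR^n \;\big|\; \sigma_y\cdot wy\ge0 \text{ if }\sigma_y\ne0,\quad wy=0\text{ if }\sigma_y=0\quad (y\in Y)\big\}.
\]
It contains $c$. Since $Y$ contains the unit vectors, $C$ lies in an orthant. Hence $\{w\in C\mid\|w\|_1=1\}$ is a rational polytope of dimension at most $n-1$. A rational point of a rational polytope can be written in polynomial time as a convex combination of affinely independent vertices~\cite[Theorem~6.5.11]{GLS88}. We apply this to $c/\|c\|_1$ and obtain $s\le n$ extreme rays of $C$ such that $c$ is a positive combination of their generators.

Each of these rays is orthogonal to $n-1$ linearly independent vectors from $Y$. The signed maximal minors of these vectors form an integer vector that, up to sign, generates the ray. Its length is the volume spanned by the $n-1$ vectors, which is at most $R^{n-1}$. Let $r_1,\dots,r_s\in C$ be the generators obtained in this way and set $\tilde c:=r_1+\dots+r_s$. Then $\|\tilde c\|\le nR^{n-1}$.

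If $\sigma_y=0$, then $r_jy=0$ for all $j$. Otherwise $\sigma_y\cdot r_jy\ge0$ for all $j$, and at least one of these inequalities is strict because $\sigma_y\cdot cy>0$. In both cases $\sign(\tilde cy)=\sigma_y$.
\end{proof}

\section{A basis for every scale}\label{sec:basis}

A \emph{$\gamma$-SVP oracle} takes a basis of a rational lattice $\Lambda$ of rank $k$ and returns a nonzero vector of $\Lambda$ of length at most $\gamma(k)\cdot\sv(\Lambda)$. In Sections~\ref{sec:basis} and~\ref{sec:witness} we assume such an oracle and abbreviate
\[
  \gamma:=\gamma(n),\qquad m:=\lceil\sqrt n\,\rceil .
\]
Note that $n\le m^2\le 2n$. For a rational \emph{scale} $\theta>0$ we define
\[
  \|x\|_\theta:=\Big(\frac{\|x\|^2}{N^2}+\frac{(cx)^2}{\theta^2}\Big)^{1/2}.
\]
This is the Euclidean length of $\varphi(x):=(x/N,\;cx/\theta)\in\setR^{n+1}$. We will use repeatedly that
\begin{equation}\label{eq:norm}
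  \|x\|\le N\|x\|_\theta\qquad\text{and}\qquad |cx|\le\theta\|x\|_\theta .
\end{equation}

The vectors in~\cite{RS17} are built so that they contain an additive basis. An arbitrary vector $c$ need not contain one, and there may be no short integer points near the hyperplane $cx=0$ at all. The following lemma finds a subspace that contains all such points and in which rounding is cheap.

\begin{lemma}\label{lem:basis}
With a $\gamma$-SVP oracle, one can compute in polynomial time linearly independent vectors $b_1,\dots,b_k\in\setZ^n$ (possibly $k=0$) whose span $V$ has the following properties.
\begin{enumerate}
\item[(a)] Every $z\in\setZ^n$ with $\|z\|_\theta\le2$ lies in $V$.
\item[(b)] $\|b_i\|_\theta\le2\gamma m$ for all $i$.
\item[(c)] For every rational $x\in V$ one can compute in polynomial time a point $y\in V\cap\setZ^n$ with $\|x-y\|_\theta\le\gamma m$.
\end{enumerate}
\end{lemma}
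\begin{proof}
We choose the vectors one by one, and we maintain that the Gram--Schmidt vectors of $\varphi(b_1),\dots,\varphi(b_j)$ have length at most $2\gamma$. Babai's nearest plane method~\cite{Bab86} subtracts from any given vector an integer combination of $\varphi(b_1),\dots,\varphi(b_j)$ so that all $j$ Gram--Schmidt coefficients of the result lie in $[-\frac12,\frac12]$. The component of the result in the span of these vectors then has length at most $\gamma\sqrt j$. This proves (c).

Suppose that $b_1,\dots,b_j$ have been chosen. If $j=n$, we stop and (a) is trivial. Otherwise, let $\pi$ be the projection onto the orthogonal complement of $\varphi(b_1),\dots,\varphi(b_j)$. Then $\Lambda:=\pi(\varphi(\setZ^n))$ is a rational lattice of rank $n-j$. We compute a basis of $\Lambda$ and call the oracle, which returns a vector $u$.

If $\|u\|>2\gamma$, we stop. In this case $\sv(\Lambda)>2$. Every $z\in\setZ^n$ with $\|z\|_\theta\le2$ therefore has $\pi(\varphi(z))=\mathbf 0$, and this is (a).

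If $\|u\|\le2\gamma$, we solve a system of linear Diophantine equations to find $b\in\setZ^n$ with $\pi(\varphi(b))=u$. Reducing $b$ by the nearest plane method gives $b_{j+1}$. Its Gram--Schmidt vector is $u$, and
\[
  \|b_{j+1}\|_\theta^2\le4\gamma^2+j\gamma^2\le4\gamma^2m^2 .
\]
This is (b). By~\eqref{eq:norm} it also bounds the entries of the $b_i$, so all numbers keep polynomial size.
\end{proof}

\section{Constructing good witnesses}\label{sec:witness}

Fix a scale $\theta$ and let $V$ be the subspace from Lemma~\ref{lem:basis}. Let $c_V$ be the orthogonal projection of $c$ onto $V$. We call the scale \emph{active} if $\|c_V\|\ge\theta/(2N)$. On an inactive scale every $z\in V$ with $\|z\|\le N$ has $|cz|<\theta/2$, and there will be nothing to do.

So suppose that $\theta$ is active. Let $P$ be the orthogonal projection onto the subspace $\{v\in V\mid cv=0\}$, and put
\[
  p:=\frac{\theta}{\|c_V\|^2}\,c_V .
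\]
Then $p\in V$, $cp=\theta$, $\|p\|\le2N$ and $Pp=\mathbf 0$. Every $v\in V$ can be written as
\begin{equation}\label{eq:decomp}
  v=\frac{cv}{\theta}\,p+Pv .
\end{equation}

If witnesses were allowed to be fractional, we would take the $2n$ points $p\pm4mN\cdot Pe_i$. All of them have height $\theta$ with respect to $c$. A vector $w$ that is positive on all of them satisfies $wp>4mN|(Pw)_i|$ for every $i$, and hence $wp>4N\|Pw\|$. In other words, on $V$ the part of $w$ that is not proportional to $c$ is small. To obtain integral witnesses, we first stretch these points, which changes no sign, and then round them. Formally, let
\[
  x_i^{\pm}:=2\gamma m\cdot\big(p\pm4mN\cdot Pe_i\big)\in V\qquad(i=1,\dots,n),
\]
and let $y_i^\pm\in V\cap\setZ^n$ be the point that Lemma~\ref{lem:basis}(c) returns for $x_i^\pm$. We write $Y_\theta$ for the set of these rounded points.

\begin{definition}
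A vector $w\in\setR^n$ is \emph{critical on scale $\theta$} if $wy>0$ for all $y\in Y_\theta$.
\end{definition}

The next lemma is the core of the algorithm. It says that the rounding does no harm.

\begin{lemma}\label{lem:critical}
Let $\theta$ be an active scale.
\begin{enumerate}
\item[(a)] Every $y\in Y_\theta$ has $cy>0$ and $\|y\|\le26\gamma nN$.
\item[(b)] If $w$ is critical on scale $\theta$, then there is a scalar $\lambda>0$ such that
\[
   |(\lambda w-c)z|<\frac\theta2\qquad\text{for all }z\in V\text{ with }\|z\|\le N .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y=y_i^\pm$ and $x=x_i^\pm$. We have $cx=2\gamma m\theta$ and $\|x-y\|_\theta\le\gamma m$. By~\eqref{eq:norm} this gives $cy\ge\gamma m\theta>0$ and
\[
  \|y\|\le2\gamma m(2N+4mN)+\gamma mN\le13\gamma m^2N\le26\gamma nN .
\]
This proves (a).

For (b), abbreviate $a:=wp$ and $h:=N\|Pw\|$. Since $P$ is symmetric, \eqref{eq:decomp} yields
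\begin{equation}\label{eq:wv}
  wv=\frac a\theta\,cv+(Pw)v\qquad\text{for all }v\in V .
\end{equation}
Together with~\eqref{eq:norm}, this implies
\begin{equation}\label{eq:dual}
  |wv|\le(|a|+h)\cdot\|v\|_\theta\qquad\text{for all }v\in V .
\end{equation}

\begin{claim}\label{cl:tilt}
$a>0$ and $h<a/2$.
\end{claim}
\begin{proofofclaim}
Pick an index $i$ with $|(Pw)_i|\ge\|Pw\|/m$. For one of the two points $x\in\{x_i^+,x_i^-\}$ we have
\[
  wx=2\gamma m\big(a-4mN|(Pw)_i|\big)\le2\gamma m(a-4h).
\]
Let $y$ be its rounding. Since $y-x\in V$, we can apply~\eqref{eq:dual}. As $w$ is critical,
\[
  0<wy\le2\gamma m(a-4h)+\gamma m(|a|+h)=\gamma m\cdot(2a+|a|-7h).
\]
Thus $2a+|a|>7h\ge0$. This forces $a>0$, and then $h<\frac37a$.
\end{proofofclaim}

Now set $\lambda:=\theta/a$. For $z\in V$ with $\|z\|\le N$, equation~\eqref{eq:wv} and Claim~\ref{cl:tilt} give
\[
  |(\lambda w-c)z|=\lambda\,|(Pw)z|\le\frac{\theta h}{a}<\frac\theta2 . \qedhere
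\]
\end{proof}

\section{A $2^{O(n^2)}N^{n-1}$ bound on the weights}

It remains to collect the witnesses from all scales. We state the result for a general oracle.

\begin{theorem}\label{thm:oracle}
With a $\gamma$-SVP oracle, one can compute in polynomial time, for any $c\in\setQ^n$ and $N$, an $N$-equivalent vector $\tilde c\in\setZ^n$ with
\[
  \|\tilde c\|\le\big(52\,n\,\gamma(n)\,N\big)^{n-1}.
\]
\end{theorem}
\begin{proof}
Recall that $c$ may be assumed to be integral and nonzero. Let $Y$ consist of
\begin{enumerate}
\item[(i)] the unit vectors,
\item[(ii)] the sets $Y_\theta$ for all active scales $\theta=2^j$ with $0\le j\le\lceil\log_2(N\|c\|_1)\rceil$, and
\item[(iii)] the vectors $b_1,\dots,b_k$ from Lemma~\ref{lem:basis} for the scale $\theta_0:=1/(4\gamma m)$.
\end{enumerate}
The number of scales is polynomial in the input size, so $Y$ can be computed in polynomial time. By Lemma~\ref{lem:basis}(b) and~\eqref{eq:norm}, the vectors in (iii) satisfy $\|b_i\|\le2\gamma mN$ and $|cb_i|\le\frac12$. Since $cb_i$ is an integer, $cb_i=0$. Together with Lemma~\ref{lem:critical}(a), we see that all vectors in $Y$ have length at most $R:=26\gamma nN$.

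We show that $Y$ is a witness set. Let $w$ have the same signs as $c$ on $Y$, and let $z\in\setZ^n$ with $\|z\|\le N$.

If $cz=0$, then $\|z\|_{\theta_0}\le1$. By Lemma~\ref{lem:basis}(a), $z$ lies in the span of the vectors in (iii). The vector $w$ is orthogonal to all of them, so $wz=0$.

If $cz>0$, then $1\le cz\le N\|c\|_1$. Hence one of the numbers $\theta=2^j$ considered in (ii) satisfies $\theta/2<cz\le\theta$. Then $\|z\|_\theta\le\sqrt2$, so $z$ lies in the subspace $V$ for this scale. The scale is active, because $N\|c_V\|\ge c_Vz=cz>\theta/2$. By Lemma~\ref{lem:critical}(a), $w$ is critical on scale $\theta$. Lemma~\ref{lem:critical}(b) now gives a $\lambda>0$ with
\[
  \lambda\, wz>cz-\frac\theta2>0 .
\]

If $cz<0$, we apply the previous case to $-z$.

Finally, Lemma~\ref{lem:cramer} computes an integer vector $\tilde c$ that has the same signs as $c$ on $Y$. It is $N$-equivalent to $c$, and $\|\tilde c\|\le nR^{n-1}\le(2R)^{n-1}$.
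\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In polynomial time, the LLL algorithm~\cite{LLL82} finds a nonzero vector of length at most $2^{(k-1)/2}\sv(\Lambda)$ in a rational lattice $\Lambda$ of rank $k$. So we can apply Theorem~\ref{thm:oracle} with $\gamma(n)=2^{\lfloor n/2\rfloor}$.
\end{proof}

Stronger lattice algorithms give shorter weights. For $2\le\kappa\le n$, block reduction~\cite{Sch87,GN08} with the exact algorithm of~\cite{MV13} as a subroutine achieves the factor $\gamma=\kappa^{O(n/\kappa)}$. It is deterministic and runs in time $2^{O(\kappa)}$ times a polynomial in the input size. Theorem~\ref{thm:oracle} then gives the following trade-off.

\begin{corollary}\label{cor:tradeoff}
For $2\le\kappa\le n$, an $N$-equivalent integer vector with
\[
  \log_2\|\tilde c\|\le(n-1)\log_2N+O\Big(\frac{n^2\log\kappa}{\kappa}\Big)
\]
can be computed in time $2^{O(\kappa)}$ times a polynomial in the input size.
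\end{corollary}

For $\kappa=\Theta(\log n)$ the running time is polynomial and the error term is $O(n^2\log\log n/\log n)$. For $\kappa=n$ we reach the existence bound $(nN)^{O(n)}$, in time $2^{O(n)}$ times a polynomial in $\log N$ and the size of $c$.

\begin{corollary}\label{cor:kernel}
Let $U\ge1$. A rational linear inequality or equation in $n$ variables can be replaced in polynomial time by one that has the same solutions in $\{0,\dots,U\}^n$ and whose coefficients are integers with $O(n^2+n\log U)$ bits. In particular, Knapsack and Subset Sum with $n$ items have deterministic kernels with $O(n^3)$ bits.
\end{corollary}
\begin{proof}
For a constraint $ax\le\beta$, $ax\ge\beta$ or $ax=\beta$, apply Theorem~\ref{thm:main} to the vector $(a,-\beta)$ with $N:=\lceil\sqrt{n+1}\,\rceil U$. For all $x\in\{0,\dots,U\}^n$ the vector $(x,1)$ has length at most $N$, so the sign of $ax-\beta$ is preserved. The signs of the coefficients are preserved as well, since the unit vectors are short. An instance of Subset Sum consists of one such constraint with $U=1$, and the decision version of Knapsack consists of two.
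\end{proof}

Using Corollary~\ref{cor:tradeoff} instead, the kernels have $O(n^3\log\log n/\log n)$ bits. One can also run the algorithm of Frank and Tardos first, with parameter $\lceil\sqrt n\,\rceil N+1$. It returns an $N$-equivalent vector whose size is polynomial in $n$ and $\log N$. Hence the combined algorithm is strongly polynomial in the same sense as theirs.

\section{Lattices as knapsack hyperplanes}\label{sec:converse}

We now prove Theorem~\ref{thm:converse}. In this section a basis $b_1,\dots,b_k$ is written as the rows of a matrix $B$, and $x$ denotes a row vector. We recall the properties of an LLL-reduced basis~\cite{LLL82}. Its Gram--Schmidt coefficients are at most $\frac12$ in absolute value, its Gram--Schmidt vectors satisfy $\|b_{j+1}^*\|^2\ge\frac12\|b_j^*\|^2$, and $\prod_i\|b_i\|$ is at most $2^{k^2}$ times the determinant of the lattice.

The first step is to move a given lattice into a hyperplane of $\setZ^{k+1}$ with little distortion.

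\begin{lemma}\label{lem:embed}
Let $B$ be an LLL-reduced basis of an integer lattice of rank $k$, where $1\le k\le d$, and let $M:=2(d+1)(2d)^d$. In time polynomial in $d$ and the size of $B$, one can compute a matrix $G\in\setZ^{k\times(k+1)}$ and a vector $c\in\setZ^{k+1}$ such that
\begin{enumerate}
\item[(a)] $\frac M2\|xB\|\le\|xG\|\le2M\|xB\|$ for all $x\in\setR^k$;
\item[(b)] $c$ spans the kernel of $G$, has an entry $\pm1$, and $\|c\|$ is the determinant of the lattice generated by the rows of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L:=(I+F)D$, where the strictly lower triangular matrix $F$ contains the Gram--Schmidt coefficients and $D$ is the diagonal matrix with entries $\|b_j^*\|$. Then $L$ is lower triangular and $\|xL\|=\|xB\|$ for all $x$.

Since $b_1$ is a nonzero integer vector, $\|b_j^*\|\ge2^{-d}$ for all $j$. The operator norm of $F$ is at most $k$, so $(I+F)^{-1}=\sum_{j<k}(-F)^j$ has operator norm at most $k^k$. Therefore
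\begin{equation}\label{eq:coeff}
  \|x\|\le(2d)^d\,\|xB\|\qquad\text{for all }x\in\setR^k .
\end{equation}

Up to sign, the entries of $L$ are square roots of rational numbers. So we can compute a lower triangular integer matrix $T$ with $|T_{ij}-ML_{ij}|\le1$ for all $i,j$. Define
\[
  G:=(T\mid\mathbf 0)+(\mathbf 0\mid I_k),
\]
where $\mathbf 0$ is a single zero column. The matrix $G-(ML\mid\mathbf 0)$ has operator norm at most $k+1$. By~\eqref{eq:coeff},
\[
  \big|\,\|xG\|-M\|xB\|\,\big|\le(d+1)\|x\|\le\frac M2\|xB\| ,
\]
which proves (a).

Let $c$ be the vector of signed $k\times k$ minors of $G$. The last $k$ columns of $G$ form a lower triangular matrix with ones on the diagonal. Thus $G$ has rank $k$, the vector $c$ spans its kernel, and $c_1=\pm1$. By the Cauchy--Binet formula, $\|c\|^2=\det(GG^T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $(\Lambda,r)$ be an instance of rank $d$. Put $\gamma:=\gamma(d+1)$, let $M$ be as in Lemma~\ref{lem:embed}, and set $N:=2Mr$. We maintain a sublattice $\Lambda'\subseteq\Lambda$ that contains all vectors of $\Lambda$ of length at most $r$. Initially $\Lambda'=\Lambda$.

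Let $k$ be the rank of $\Lambda'$. If $k=0$, then $\sv(\Lambda)>r$ and we stop. Otherwise we compute an LLL-reduced basis $B$ of $\Lambda'$ and apply Lemma~\ref{lem:embed} to obtain $G$ and $c$. There are two cases.

\emph{Case $\|c\|\le(\gamma N)^k$.} By Minkowski's theorem, a lattice of rank $k$ and determinant $\Delta$ contains a nonzero vector of length at most $\sqrt k\,\Delta^{1/k}$. So some nonzero $x\in\setZ^k$ has $\|xG\|\le\sqrt k\,\gamma N$. By Lemma~\ref{lem:embed}(a),
\[
  \sv(\Lambda)\le\|xB\|\le\frac2M\sqrt k\,\gamma N\le4\sqrt d\,\gamma r=\alpha r ,
\]
and we stop.

\emph{Case $\|c\|>(\gamma N)^k$.} We run the assumed algorithm on $(c,N)$ in dimension $k+1$. It returns an $N$-equivalent integer vector with $\|\tilde c\|\le(\gamma N)^k<\|c\|$. This vector is nonzero, because it has the same signs as $c$ on the unit vectors. Since $c$ has an entry $\pm1$, no shorter nonzero integer vector is parallel to $c$. Hence $G\tilde c\ne\mathbf 0$, and
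\[
  \Lambda'':=\{xB\mid x\in\setZ^k,\ xG\tilde c=0\}
\]
has rank $k-1$. If $x\in\setZ^k$ and $\|xB\|\le r$, then $z:=xG$ is an integer vector with $\|z\|\le N$ and $cz=0$. By equivalence, $\tilde cz=0$, so $xB\in\Lambda''$. We can therefore continue with $\Lambda''$ in place of $\Lambda'$.

After at most $d$ such steps we know that $\sv(\Lambda)>r$ or that $\sv(\Lambda)\le\alpha r$. Either conclusion decides the gap problem.

It remains to bound the size of the numbers. The linear map $xB\mapsto xG\tilde c$ is integral on $\Lambda'$, and by Lemma~\ref{lem:embed}(a) it has norm at most $2M\|\tilde c\|$. It is a multiple of a primitive dual vector $v$ of $\Lambda'$, and $\Lambda''$ consists of the vectors of $\Lambda'$ orthogonal to $v$. Consequently
\[
  \det\Lambda''=\|v\|\cdot\det\Lambda'\le2M(\gamma N)^d\cdot\det\Lambda' .
\]
The factor is the same in every step, so all determinants have polynomial size. All basis vectors have length at least $1$, and hence the LLL-reduced bases have polynomial size as well.
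\end{proof}

Theorems~\ref{thm:oracle} and~\ref{thm:converse} place weight reduction with the bound $(\gamma N)^{n-1}$ between the decision version and the search version of the $\gamma$-approximate shortest vector problem, up to polynomial factors in the approximation ratio. What they leave open is the case of small $N$. For $N=\lceil\sqrt n\,\rceil$, which covers all $0/1$ problems, we obtain $O(n^2\log\log n/\log n)$ bits per weight in polynomial time, while $O(n\log n)$ bits are possible in principle.

\begin{thebibliography}{MTT61}

\bibitem[Bab86]{Bab86} L.~Babai. On Lovász' lattice reduction and the nearest lattice point problem. \emph{Combinatorica} 6, 1986.

\bibitem[DP26]{DP26} A.~Del Pia. A quadratic upper bound on the Chvátal rank of polytopes in the 0/1-cube. arXiv:2609.32210, 2026.

\bibitem[DT20]{DT20} D.~Dadush and S.~Tiwari. On the complexity of branching proofs. In \emph{Computational Complexity Conference}, 2020.

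\bibitem[EHK+23]{EHK23} F.~Eisenbrand, C.~Hunkenschröder, K.-M.~Klein, M.~Koutecký, A.~Levin and S.~Onn. Reducibility bounds of objective functions over the integers. \emph{Oper. Res. Lett.} 51, 2023.

\bibitem[EKMR17]{EKMR17} M.~Etscheid, S.~Kratsch, M.~Mnich and H.~Röglin. Polynomial kernels for weighted problems. \emph{J. Comput. Syst. Sci.} 84, 2017.

\bibitem[FT87]{FT87} A.~Frank and É.~Tardos. An application of simultaneous Diophantine approximation in combinatorial optimization. \emph{Combinatorica} 7, 1987.

\bibitem[GLS88]{GLS88} M.~Grötschel, L.~Lovász and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[GN08]{GN08} N.~Gama and P.~Q.~Nguyen. Finding short lattice vectors within Mordell's inequality. In \emph{STOC}, 2008.

\bibitem[Hås94]{Has94} J.~Håstad. On the size of weights for threshold gates. \emph{SIAM J. Discrete Math.} 7, 1994.

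\bibitem[HJLS89]{HJLS89} J.~Håstad, B.~Just, J.~C.~Lagarias and C.~P.~Schnorr. Polynomial time algorithms for finding integer relations among real numbers. \emph{SIAM J. Comput.} 18, 1989.

\bibitem[HN10]{HN10} D.~Harnik and M.~Naor. On the compressibility of NP instances and cryptographic applications. \emph{SIAM J. Comput.} 39, 2010.

\bibitem[Jia22]{Jia22} H.~Jiang. Minimizing convex functions with rational minimizers. \emph{J. ACM} 70, 2022.

\bibitem[JRW21]{JRW21} B.~M.~P.~Jansen, S.~K.~Roy and M.~Włodarczyk. On the hardness of compressing weights. In \emph{MFCS}, 2021.

\bibitem[KLM19]{KLM19} D.~M.~Kane, S.~Lovett and S.~Moran. Near-optimal linear decision trees for $k$-SUM and related problems. \emph{J. ACM} 66, 2019.

\bibitem[LLL82]{LLL82} A.~K.~Lenstra, H.~W.~Lenstra and L.~Lovász. Factoring polynomials with rational coefficients. \emph{Math. Ann.} 261, 1982.

\bibitem[MTT61]{MTT61} S.~Muroga, I.~Toda and S.~Takasu. Theory of majority decision elements. \emph{J. Franklin Inst.} 271, 1961.

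\bibitem[MV13]{MV13} D.~Micciancio and P.~Voulgaris. A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations. \emph{SIAM J. Comput.} 42, 2013.

\bibitem[RS17]{RS17} T.~Rothvoß and L.~Sanità. 0/1 polytopes with quadratic Chvátal rank. \emph{Oper. Res.} 65, 2017. Preprint on arXiv, 2012.

\bibitem[Sch87]{Sch87} C.~P.~Schnorr. A hierarchy of polynomial time lattice basis reduction algorithms. \emph{Theoret. Comput. Sci.} 53, 1987.

\bibitem[SVC11]{SVC11} N.~J.~A.~Sloane, V.~A.~Vaishampayan and S.~I.~R.~Costa. A note on projecting the cubic lattice. \emph{Discrete Comput. Geom.} 46, 2011.

\end{thebibliography}

\appendix

\section{A lower bound on the exponent of $N$}\label{sec:exponent}

The following standard example shows that no method, however slow, can improve the exponent in Theorem~\ref{thm:main}. It also shows that for $N\ge2^n$ the bit length in that theorem is optimal up to a constant factor.

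\begin{lemma}
Let $N\ge2$, $K:=N-1$ and $c:=(1,K,K^2,\dots,K^{n-1})$. Then every integer vector $\tilde c$ that is $N$-equivalent to $c$ has $\|\tilde c\|\ge(N-1)^{n-1}$.
\end{lemma}
\begin{proof}
For $i<n$, the vector $z:=Ke_i-e_{i+1}$ has $\|z\|\le N$ and $cz=0$. Hence $\tilde c_{i+1}=K\tilde c_i$. The choice $z=e_1$ shows that $\tilde c_1\ge1$. It follows that $\tilde c_n\ge K^{n-1}$.
\end{proof}

\end{document}
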